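\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Scattering at the critical regularity for the cubic fourth-order Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the equation $iu_t+\Delta^2u+|u|^2u=0$ on $\R^n$, $5\le n\le7$, is globally well-posed and scatters in $H^s(\R^n)$ for every $s\ge s_c=\frac{n-4}2$. The scaling-critical endpoint is included, and the data need be neither small nor symmetric. Global well-posedness also holds in $\dot H^{s_c}(\R^n)$. The proof uses an $I$-method in the time variable, whose almost conservation law lasts for an exponentially long time, and an interaction virial estimate with a power gain.
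\end{abstract}

\section{Introduction}
We study rough solutions of the defocusing cubic fourth-order Schr\"odinger equation
\begin{equation}\label{Eq}
\begin{cases}
i\partial_tu+\Delta^2u+|u|^2u=0,\qquad (t,x)\in\R\times\R^n,\\
u(0)=u_0,
\end{cases}
\end{equation}
in the dimensions $5\le n\le7$, where it is mass-supercritical and energy-subcritical. The scaling
\begin{equation}\label{scaling}
u^\Lambda(t,x)=\Lambda^{-2}u(\Lambda^{-4}t,\Lambda^{-1}x)
\end{equation}
preserves the equation, the $\dot H^{s_c}$ norm of the data and the $L^q_tL^4_x$ norm of the solution, where
\[
s_c=\frac{n-4}2,\qquad q=\frac{16}{8-n}.
\]

Fourth-order dispersion entered the modelling of laser beams through \cite{Ka,KS}; see also \cite{FIP}. The linear theory rests on the kernel bounds of Ben-Artzi, Koch and Saut \cite{BKS}. For the large data theory at a regularity controlled by a conservation law we refer to Pausader \cite{P07,P09}, Miao, Xu and Zhao \cite{MXZ}, and Pausader and Shao \cite{PS}. Below the energy space, Miao, Wu and Zhang \cite{MWZ} obtained global well-posedness and scattering for \eqref{Eq} in $H^s$ when
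\[
s>\tfrac{16}{11}\quad(n=5),\qquad s>\tfrac{16}9\quad(n=6),\qquad s>\tfrac{45}{23}\quad(n=7).
\]
Dinh \cite{Di2} treated general powers, with higher thresholds in the cubic case. We know of no improvement on the exponents above. In the other direction, \eqref{Eq} is ill-posed in $H^s$ for $0<s<s_c$ \cite{Di1}.

More is known for the second-order cubic equation on $\R^3$, whose critical exponent is $\frac12$. After the work of Bourgain \cite{Bo} and of Colliander, Keel, Staffilani, Takaoka and Tao \cite{C02,C04}, scattering for all $s>\frac12$ was proved by Dodson \cite{Do1} for radial data and recently by Su and Zhao \cite{SZ} for general data; see \cite{MMSZ} for other powers. The large data results at $s=\frac12$ assume either an a priori bound on the critical norm \cite{KM} or further conditions on the data \cite{Do2,SW}. Conditional results of the first kind for fourth-order equations are in \cite{MZ}. An unconditional critical result is known for the radial cubic wave equation \cite{Do3}.

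We lower the thresholds of \cite{MWZ} to the optimal values $\frac12$, $1$, $\frac32$, and we include the endpoint.

\begin{theorem}\label{main}
Let $5\le n\le7$ and $s\ge s_c$. Then \eqref{Eq} is globally well-posed in $H^s(\R^n)$. Every solution belongs to $L^\infty(\R;H^s)\cap L^q(\R;L^4)$, and there are $u_\pm\in H^s$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta^2}u_\pm\|_{H^s}=0 .
\]
If $s>s_c$, then moreover
\begin{equation}\label{uniform}
\|u\|_{L^q(\R;L^4)}\le C_s(1+\|u_0\|_{H^s})^{C_s},\qquad \sup_{t\in\R}\|u(t)\|_{H^s}\le C(s,\|u_0\|_{H^s}).
\end{equation}
\end{theorem}

Global existence does not require finite mass.

\begin{theorem}\label{hom}
For $5\le n\le7$, problem \eqref{Eq} is globally well-posed in $\dot H^{s_c}(\R^n)$.
\end{theorem}

At $s=s_c$ our bounds depend on the profile of $u_0$, and not only on its norm. Theorem \ref{main} and Proposition \ref{local} below give scattering for an open dense set of data in $\dot H^{s_c}$. We do not prove it for all data of infinite mass.

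Smooth solutions conserve the mass $\|u\|_2^2$ and the energy
\[
E(u)=\tfrac12\|\Delta u\|_2^2+\tfrac14\|u\|_4^4 .
\]
The $I$-method of \cite{C02,C04}, used in \cite{MWZ}, follows the energy of a spatial regularization of $u$. We regularize in time instead. Rescale so that $u$ is small in $L^q_tL^4_x$ on unit time intervals. To produce the temporal frequency $\lambda$ from frequencies of size one takes about $\lambda$ nonlinear interactions. We turn this into a decomposition $u=a+b$, where $a$ has frequencies below $\lambda/10$, and $b$ is square summable over unit time intervals with a bound independent of their number. It follows that the energy below temporal frequency $\lambda$ stays under control for a time $e^{c\lambda}$.

The exponential is what reaches the endpoint. If $u_0\in\dot H^{s_c}$, there are arbitrarily large spatial frequencies $K$ near which the squared critical norm of $u_0$ is at most $1/\log K$. This allows $\lambda$ to be nearly $(\log K)^{4/(8-n)}$. Since $n>4$, the time $e^{c\lambda}$ then exceeds every power of $K$, while rescaling costs only a power of $K$. For scattering it is therefore enough to have an averaged decay estimate with any power rate. We obtain one from a two-particle virial identity.

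Several ingredients have precedents. Estimating the energy increment on the whole interval, through $L^2_t$ bounds for high frequencies, is the strategy of \cite{Do1,SZ}. Exponentially slow exchange of energy between fast and slow modes is classical in Hamiltonian mechanics \cite{BGG}. Tree expansions and fractional time regularity were used for Schr\"odinger equations in \cite{Ch} and \cite{Pe}, respectively. The tensor product formulation of interaction estimates is from \cite{CGT} and was applied to \eqref{Eq} in \cite{MWZ}. The passage from a truncated interaction estimate to scattering follows Dodson and Murphy \cite{DM} and Tao \cite{T}. A different virial argument for non-radial fourth-order problems appears in \cite{PS,IKN}.

Section 2 contains the linear estimates and the local theory. The virial estimate is proved in Section 3 and the almost conservation law in Section 4. Section 5 combines them with the choice of scale.

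We end with notation. We write $X\lesssim Y$ for $X\le CY$, where $C$ depends only on $n$ and on fixed cutoffs unless we say otherwise. We put $F(z)=|z|^2z$, $\langle t\rangle=1+|t|$, $(f,g)=\operatorname{Re}\int f\bar g$ and $H^\infty=\bigcap_kH^k$. In $L^aL^b$ the first exponent refers to time, and $S(I)=L^q(I;L^4)$. Along with $q$ we use $p=16/n$, so that
\[
2<p<4<q\le16,\qquad \frac1{p'}=\frac1p+\frac2q>\frac12,\qquad \frac2q=1-\frac n8 .
\]
Fix an even $\psi\in C_c^\infty((-2,2))$ with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$, and let $\varphi=\psi^2$. The spatial and temporal frequency cutoffs are
\[
P_{\le N}=\varphi(|\nabla|/N),\quad P_{>N}=1-P_{\le N},\quad P=P_{\le1},\qquad Q_\mu=\varphi(-i\partial_t/\mu).
\]
Thus $Q_\mu$ is convolution in time with $\rho_\mu(t)=\mu\rho_1(\mu t)$, where $\rho_1$ is a real even Schwartz function of integral one. The spectrum of a function is the support of its Fourier transform in the variables $(\tau,\xi)$ dual to $(t,x)$.

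\section{Strichartz Estimates and the Local Theory}
By \cite{BKS}, the kernel $\mathcal K_t$ of $e^{it\Delta^2}$ satisfies $\|\partial_x^\nu\mathcal K_t\|_\infty\lesssim|t|^{-(n+|\nu|)/4}$ for $|\nu|\le n$. The case $|\nu|=n$ bounds the part of the kernel at frequency $N$ by $CN^{-n}|t|^{-n/2}$. Summing over dyadic $N$ and interpolating with the $L^2$ isometry, we get
\begin{gather}
\|e^{it\Delta^2}\|_{L^{4/3}\to L^4}\lesssim|t|^{-n/8},\qquad \|Pe^{it\Delta^2}\|_{L^1\to L^\infty}\lesssim\langle t\rangle^{-n/4},\label{disp}\\
\|P_{>N}e^{it\Delta^2}\|_{L^{4/3}\to L^4}\lesssim\Gamma(t):=\min\{|t|^{-n/8},|t|^{-n/4}\}\qquad(N\ge\tfrac12).\label{disphigh}
\end{gather}
The function $\Gamma$ is integrable because $4<n<8$. The symbol of $P_{\le2}e^{it\Delta^2}$ has $H^n$ norm $O(\langle t\rangle^n)$, which bounds the $L^1$ norm of its kernel. Hence
\begin{equation}\label{growth}
\|e^{it\Delta^2}Pf\|_4\lesssim\langle t\rangle^n\|Pf\|_4 .
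\end{equation}
We use the following Strichartz estimates \cite{P07,P09}, in which $z(t)=\int_{t_0}^te^{i(t-t')\Delta^2}G(t')\,dt'$:
\begin{align}
\|e^{it\Delta^2}f\|_{L^pL^4}&\lesssim\|f\|_2,& \|z\|_{L^\infty L^2\cap L^pL^4}&\lesssim\|G\|_{L^{p'}L^{4/3}},\label{St1}\\
\|e^{it\Delta^2}f\|_{L^qL^4}&\lesssim\|f\|_{\dot H^{s_c}},& \|z\|_{L^qL^4}&\lesssim\|G\|_{L^{q/3}L^{4/3}}.\label{St2}
\end{align}
The last one follows directly from \eqref{disp} and the Hardy--Littlewood--Sobolev inequality.

\begin{definition}
The norm of $f$ in $\ell^rL^aL^b$ is the $\ell^r$ norm of the sequence $\|f\|_{L^a([j,j+1];L^b)}$, $j\in\mathbb Z$. We set
\[
Y^r=\ell^rL^qL^4,\qquad Y=Y^\infty,\qquad Z=\ell^2L^pL^4,\qquad Z'=\ell^2L^{p'}L^{4/3}.
\]
\end{definition}

Time translations, $Q_\mu$ and $P_{\le N}$ are uniformly bounded on these spaces, and $Y^2\subset Z\subset L^2L^4\cap L^pL^4$. H\"older's inequality gives
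\begin{equation}\label{Holder}
\|f_1f_2f_3\|_{Z'}\le\|f_1\|_Z\|f_2\|_Y\|f_3\|_Y,\qquad \|fg\|_{L^1L^1}\le\|f\|_Z\|g\|_{Z'} .
\end{equation}
For scalar functions of time we have, uniformly in $1\le r\le\infty$,
\begin{equation}\label{conv}
\|\Gamma*g\|_{\ell^rL^q}\lesssim\|g\|_{\ell^rL^{q/3}},\qquad \|\Gamma*g\|_{\ell^2L^p}\lesssim\|g\|_{\ell^2L^{p'}} .
\end{equation}
To see this, use the Hardy--Littlewood--Sobolev inequality for the part $|t|\le1$ of $\Gamma$, and $\sum_j\langle j\rangle^{-n/4}<\infty$ for the rest. By \eqref{disphigh} with $N=\frac12$, \eqref{conv} and the $TT^*$ argument,
\begin{equation}\label{StZ}
\|e^{it\Delta^2}f\|_Z\lesssim\|f\|_2\qquad\text{if }\operatorname{supp}\hat f\subset\{|\xi|\ge1\}.
\end{equation}

The Duhamel operator has an integrable kernel once the low space-time frequencies are removed.

\begin{lemma}\label{lemR}
Let $\mathcal DG(t)=i\int_{-\infty}^te^{i(t-t')\Delta^2}G(t')\,dt'$. The operators
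\[
\cR_0=(1-Q_{32})P\mathcal D,\qquad \cR=(1-Q_{32}P)\mathcal D=(1-P)\mathcal D+\cR_0
\]
are space-time convolutions, and so do not enlarge spectra. Uniformly in $1\le r\le\infty$,
\[
\|\cR G\|_{Y^r}\lesssim\|G\|_{\ell^rL^{q/3}L^{4/3}},\qquad \|\cR G\|_Z\lesssim\|G\|_{Z'},\qquad \|\cR_0G\|_{L^\infty L^4}\lesssim\|G\|_{\ell^\infty L^1L^{4/3}} .
\]
\end{lemma}
\begin{proof}
The operator $\cR_0$ is convolution in time with the spatial multipliers
\[
\kappa(t,\xi)=i\varphi(|\xi|)e^{it|\xi|^4}\Big(\mathbf 1_{t>0}-\int_{-\infty}^t\rho_{32}(t')e^{-it'|\xi|^4}dt'\Big).
\]
When $|\xi|\le2$, the same integral taken over $\R$ equals $\varphi(|\xi|^4/32)=1$. Therefore $\|\kappa(t,\cdot)\|_2\lesssim\langle t\rangle^{-2}$. By the Hausdorff--Young inequality, the multiplier maps $L^{4/3}$ to $L^4$ with norm $\lesssim\langle t\rangle^{-2}\lesssim\Gamma(t)$. Now apply \eqref{disphigh} and \eqref{conv}.
\end{proof}

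The local theory is the standard one of Cazenave and Weissler \cite{CW}; see \cite{Di1} for the fourth-order equation.

\begin{proposition}[Local well-posedness]\label{local}
Each $u_0\in\dot H^{s_c}$ has a unique maximal solution $u\in C(I_{\max};\dot H^{s_c})\cap L^q_{\rm loc}(I_{\max};L^4)$. Let $I\subset I_{\max}$ be an interval.
\begin{enumerate}
\item[(i)] There is $\delta_0=\delta_0(n)\in(0,1)$ such that, if $t_0\in I$ and $\|e^{i(t-t_0)\Delta^2}u(t_0)\|_{S(I)}\le\delta_0$, then $\|u\|_{S(I)}\le2\delta_0$.
\item[(ii)] If $T^*=\sup I_{\max}<\infty$, then $\|u\|_{S([0,T^*))}=\infty$.
\item[(iii)] Let $\mathcal H$ be $\dot H^{s_c}$, or $H^s$ with $s\ge s_c$. Suppose that $u_0\in\mathcal H$, $0\in I$ and $\|u\|_{S(I)}\le M$. Then $\|u\|_{L^\infty(I;\mathcal H)}\le C(\mathcal H,M)\|u_0\|_{\mathcal H}$. The solution map is defined and continuous from a neighbourhood of $u_0$ in $\mathcal H$ into $C(I;\mathcal H)\cap S(I)$. If $I=\R$, then $u$ scatters in $\mathcal H$.
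\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{St2}, the Duhamel map is a contraction on the ball of radius $2\delta$ in $S(I)$ whenever the free evolution has norm at most $\delta\le\delta_0$. For $\sigma\ge0$ the fractional Leibniz rule gives
\[
\||\nabla|^\sigma(f_1f_2f_3)\|_{L^{p'}L^{4/3}}\lesssim_\sigma\sum_j\||\nabla|^\sigma f_j\|_{L^pL^4}\prod_{l\ne j}\|f_l\|_{L^qL^4}.
\]
Suppose the data also lie in $\dot H^\sigma$ and $\delta$ is small in terms of $\sigma$. By \eqref{St1}, the iteration then also converges with $\sigma$ derivatives in $C_tL^2\cap L^pL^4$, with a bound linear in the $\dot H^\sigma$ norm and locally Lipschitz dependence on the data. An interval with $\|u\|_{S(I)}\le M$ is a union of $O_\sigma(1+M^q)$ intervals of this kind. This gives uniqueness and (i)--(iii). Scattering follows from \eqref{St1} because $|\nabla|^\sigma F(u)\in L^{p'}(\R;L^{4/3})$.
\end{proof}

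If $u_0\in H^\infty$, conservation of energy bounds $\|u(t)\|_4$. The solution is then global and belongs to $C^1(\R;H^\infty)$.

\section{The Interaction Virial Estimate}
We allow a forcing term, since the estimate will be applied to a frequency truncation of $u$. Only the polynomial form of the bound matters, and we have not optimized the exponents.

\begin{proposition}[Averaged decay]\label{virial}
Let $J$ be a compact interval with $|J|\ge1$, and let $A\ge1$. Suppose that $v\in C^1(J;H^\infty)$ solves $iv_t+\Delta^2v+F(v)=G$, with
\[
\|v\|_{L^\infty(J;H^6)}\le A,\qquad \|G\|_{L^1(J;L^{4/3})}\le A|J|^{1/2}.
\]
Then
\[
\frac1{|J|}\int_J\|v(t)\|_4^2\,dt\lesssim A^2|J|^{-1/280}.
\]
\end{proposition}
\begin{proof}
\textbf{Step 1: the weight.} Let $(\xi,\zeta)$ be dual to $(x,y)\in\R^n\times\R^n$, and put
\[
\alpha=\xi-\zeta,\qquad\beta=|\xi|^2\xi-|\zeta|^2\zeta .
\]
With $R=|\xi|^2+|\zeta|^2$ we have $2\beta=R\alpha+(\alpha\cdot(\xi+\zeta))(\xi+\zeta)$. Thus $2\alpha\cdot\beta\ge R|\alpha|^2$ and $2|\beta|\le3R|\alpha|$, and so
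\begin{equation}\label{angle}
\alpha\cdot\beta\ge\tfrac13|\alpha||\beta| .
\end{equation}
For $L\ge1$ and $z\in\R^n$ define
\[
g(z)=\Big(1+\frac{|z|^2}{L^2}\Big)^{-1/6}\varphi\Big(\frac{|z|}{L^2}\Big),\qquad X(z)=g(z)z,\qquad m_{jk}(z)=g(z)\Big(\delta_{jk}-\frac{z_jz_k}{3(L^2+|z|^2)}\Big).
\]
Direct differentiation shows that
\begin{equation}\label{Xbounds}
|X|\lesssim L^2,\qquad\partial_kX_j=m_{jk}+O(L^{-1/3}),\qquad|\nabla m|+\sum_{l=2}^5|\nabla^lX|\lesssim L^{-1}.
\end{equation}
The trace of $m$ is nonnegative, and is at least $1$ when $|z|\le1$. By \eqref{angle}, with repeated indices summed,
\begin{equation}\label{pos}
m_{jk}(z)\alpha_j\beta_k\ge0\qquad\text{for all }z,\xi,\zeta .
\end{equation}

\textbf{Step 2: the identity.} Put $H=\Delta_x^2+\Delta_y^2$ and $\mathcal V=|v(x)|^2+|v(y)|^2$. The tensor product $\Psi=v(x)v(y)$ satisfies
\[
i\Psi_t+(H+\mathcal V)\Psi=\mathcal G:=G(x)v(y)+v(x)G(y).
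\]
Write $D=-i\nabla_{x,y}$, and evaluate $X$ and $m$ at $z=x-y$. The operator $\mathcal A=X_j\alpha_j(D)-i\dv X$ is symmetric. The action $\mathcal M=-(\mathcal A\Psi,\Psi)$ satisfies $|\mathcal M|\lesssim L^2A^4$ and
\[
\mathcal M'=(i[H+\mathcal V,\mathcal A]\Psi,\Psi)+2(i\mathcal G,\mathcal A\Psi).
\]
The last term is $O(L^2A^3\|G\|_{4/3})$, since $H^6\subset W^{1,4}$. Next, $i[\mathcal V,\mathcal A]=-X\cdot(\nabla_x-\nabla_y)\mathcal V$. Integrating by parts and using that $\dv X$ is even, we find
\begin{align*}
(i[\mathcal V,\mathcal A]\Psi,\Psi)&=\iint(\dv X)(x-y)|v(x)|^4|v(y)|^2dx\,dy\\
&\ge\iint_{|x-y|\le1}|v(x)|^4|v(y)|^2dx\,dy-CA^6L^{-1/3}.
\end{align*}
The commutator $i[H,\mathcal A]$ is $4(\partial_kX_j)\beta_k(D)\alpha_j(D)$ plus a differential operator of order at most three. The coefficients of the latter are derivatives of $X$ of orders two to five. By \eqref{Xbounds},
\[
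(i[H,\mathcal A]\Psi,\Psi)=4\big(m_{jk}\alpha_j(D)\Psi,\beta_k(D)\Psi\big)+O(A^4L^{-1/3}).
\]

To use \eqref{pos} we freeze the coefficients. Take a real $\phi\in C_c^\infty(\R^n)$ with $\|\phi\|_2=1$, and set $\phi_z(x,y)=L^{-n/4}\phi(L^{-1/2}(x-y-z))$. Then $\int\phi_z^2\,dz=1$, and
\[
m_{jk}(x-y)=\int m_{jk}(z)\phi_z^2\,dz+O(L^{-1/2}),\qquad\int|\partial_{x,y}^\nu\phi_z|^2dz\lesssim L^{-1}\quad(1\le|\nu|\le3).
\]
Commuting $\phi_z$ with $\alpha_j(D)$ and $\beta_k(D)$ and using the Cauchy--Schwarz inequality, we obtain
\[
\big(m_{jk}\alpha_j(D)\Psi,\beta_k(D)\Psi\big)=\int m_{jk}(z)\big(\alpha_j(D)(\phi_z\Psi),\beta_k(D)(\phi_z\Psi)\big)dz+O(A^4L^{-1/2}).
\]
For each $z$ the integrand is nonnegative, by Plancherel's theorem and \eqref{pos}. We now integrate $\mathcal M'$ over $J$ and choose $L=|J|^{3/14}$. This gives
\begin{equation}\label{corr}
\int_J\iint_{|x-y|\le1}|v(x)|^4|v(y)|^2dx\,dy\,dt\lesssim A^6\big(L^2|J|^{1/2}+L^{-1/3}|J|\big)\lesssim A^6|J|^{13/14}.
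\end{equation}

\textbf{Step 3: the $L^4$ norm.} Since $\|v\|_{W^{1,\infty}}\lesssim A$, we have $|v|\ge\frac12\|v\|_\infty$ on a ball of radius $c\|v\|_\infty/A\le\frac12$. The inner double integral in \eqref{corr} is therefore $\gtrsim A^{-2n}\|v\|_\infty^{2n+6}$, and
\[
\frac1{|J|}\int_J\|v\|_\infty^{2n+6}dt\lesssim A^{2n+6}|J|^{-1/14}.
\]
The result follows from $\|v\|_4^2\le A\|v\|_\infty$, H\"older's inequality and $14(2n+6)\le280$.
\end{proof}

\begin{remark}
We do not use the interaction Morawetz inequality of \cite{P09,MWZ}, which corresponds to $X(z)=z/|z|$. For that weight $(\partial_kX_j)\alpha_j\beta_k$ changes sign: it equals $-2$ at $z=e_1$, $\xi=2e_2$, $\zeta=3e_1+e_2$. The terms responsible pair the momentum density at one point with the mass current at the other. We could not account for them in the computation in \cite[Section 3]{MWZ}. Our weight is close enough to the virial weight $X(z)=z$ for \eqref{angle} to absorb them.
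\end{remark}

\section{Almost Conservation Law}
Let $0<\eta\ll1$ and $\lambda\gg1$. We consider data satisfying
\begin{equation}\label{H}
\int_{\R^n}\Big(\min\{|\xi|^4,\lambda\}+\min\{|\xi|^{n/2},|\xi|^{n-4}\}\Big)|\hat u_0(\xi)|^2d\xi\le\eta^6 .
\end{equation}
The first term is the kinetic energy truncated at temporal frequency $\lambda$. The second controls the low frequencies in $\dot H^{n/4}\subset L^4$ and the high frequencies in $\dot H^{s_c}$. Implicit constants in this section do not depend on $\eta$, $\lambda$, the data or the time interval.

Write $d_hf(t)=f(t+h)-f(t)$. We measure half a time derivative, down to the time scale $\lambda^{-1}$, by the norm
\[
\|f\|_B=\|f\|_Z+\sup_{h\in\R}\frac{\|d_hf\|_Z}{(|h|+\lambda^{-1})^{1/2}} .
\]
The norm $B'$ is defined in the same way from $Z'$. Up to constants, the supremum may be restricted to $|h|\le1$. We have $\|f\|_B\lesssim\lambda^{1/2}\|f\|_Z$, and $\cR:B'\to B$ is bounded by Lemma \ref{lemR}.

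\begin{lemma}\label{lemB}
For $1\le\mu\le\lambda$,
\begin{equation}\label{Bprop}
\mu^{1/2}\|(1-Q_\mu)f\|_Z+\mu^{-1/2}\|\partial_tQ_\mu f\|_Z+\|Q_\mu f\|_{L^\infty L^4}\lesssim\|f\|_B .
\end{equation}
If \eqref{H} holds and $w=(1-P)e^{it\Delta^2}u_0$, then
\begin{equation}\label{data}
\|Pu_0\|_4+\|w\|_Y+\|w\|_B\lesssim\eta^3 .
\end{equation}
\end{lemma}
\begin{proof}
The first two terms in \eqref{Bprop} are bounded by writing
\[
Q_\mu f-f=\int\rho_\mu(h)d_{-h}f\,dh,\qquad\partial_tQ_\mu f=\int\rho_\mu'(h)d_{-h}f\,dh .
\]
Bernstein's inequality in time and $Z\subset L^pL^4$ then give $\|(Q_\nu-Q_{\nu/2})f\|_{L^\infty L^4}\lesssim\nu^{1/p-1/2}\|f\|_B$ for $2\le\nu\le\lambda$. They also give $\|Q_\nu f\|_{L^\infty L^4}\lesssim\|f\|_Z$ for $1\le\nu\le2$. As $p>2$, we can sum over $\nu=\mu,\mu/2,\dots$ to bound the third term.

The first two bounds in \eqref{data} follow from Sobolev embedding and \eqref{St2}. By \eqref{StZ}, $\|w\|_Z\lesssim\eta^3$ and
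\[
\|d_hw\|_Z^2\lesssim\int\min\{1,|h||\xi|^4\}|\hat u_0|^2d\xi\le(|h|+\lambda^{-1})\eta^6 .\qedhere
\]
\end{proof}

\begin{proposition}[Almost conservation law]\label{ACL}
Let $c_0=1/2000$. For every sufficiently small $\eta>0$ there is $\lambda_0\ge2$ with the following property. Let $\lambda\ge\lambda_0$, let $u_0\in H^\infty$ satisfy \eqref{H}, and suppose that the solution of \eqref{Eq} obeys
\begin{equation}\label{apriori}
\|u\|_{S([0,T])}^q\le e^{c_0\lambda}.
\end{equation}
Then, with $\chi=\mathbf 1_{[0,T]}$,
\begin{equation}\label{concl}
\Theta(T):=\|\chi u\|_Y+\sup_{0\le t\le T}\|Pu(t)\|_4\le\eta,\qquad\|\chi P_{>\lambda}u\|_Z\le1 .
\end{equation}
\end{proposition}
\begin{proof}
We shall show that \eqref{apriori} and $\Theta(T)\le\eta$ imply
\begin{equation}\label{goal}
\|\chi(1-P)u\|_Y+\|\chi P_{>\lambda}u\|_Z\lesssim\eta^3,\qquad\|Pu(T)\|_4\lesssim\eta^{3/2}.
\end{equation}
Applied to every $T'\le T$, this improves the assumption to $\Theta(T)\le C\eta^{3/2}\le\eta/2$. Since $\Theta$ is continuous and nondecreasing and $\Theta(0)\lesssim\eta^3$, the proposition follows.

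\textbf{Step 1: extension to the line.} Outside $[0,T]$ we redefine $u$ by the free flow. Thus $u=e^{it\Delta^2}u_0+\mathcal D(\chi F(u))$ on $\R$, and $u$ is bounded in every $H^k$. Put $a_0=Q_{32}Pu$. The operator $Q_{32}$ acts as the identity on $Pe^{it\Delta^2}u_0$, so
\begin{equation}\label{inteq}
u=a_0+w+\cR(\chi F(u)),\qquad Pu=a_0+\cR_0(\chi F(u)).
\end{equation}
Lemma \ref{lemR} and \eqref{data} give
\begin{equation}\label{ua0}
\|u-a_0\|_Y+\|Pu-a_0\|_{L^\infty L^4}\lesssim\eta^3 .
\end{equation}
This proves the bound for $(1-P)u$ in \eqref{goal}.

The norm $\|Pu(t)\|_4$ may grow away from $[0,T]$, so we use the weight
\[
\omega(t)=(1+\dist(t,[0,T]))^{-n-1}.
\]
By \eqref{growth}, $\omega(t)\|Pu(t)\|_4\lesssim\eta(1+\dist(t,[0,T]))^{-1}$. Also $\omega(t)\le\langle h\rangle^{n+1}\omega(t+h)$, so convolution with a fixed Schwartz function preserves weighted bounds. Together with \eqref{apriori}, this yields
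\begin{equation}\label{a0}
\|\omega a_0\|_{L^\infty L^4}+\|\omega\partial_ta_0\|_{L^\infty L^4}\lesssim\eta,\qquad\|\omega a_0\|_{Y^q}^q\lesssim e^{c_0\lambda}.
\end{equation}
Let $\theta=Q_1\chi$, a real Schwartz function with spectrum in $[-2,2]$. Both $\chi-\theta$ and $\theta'$ decay rapidly away from $\{0,T\}$, uniformly in $T$. In particular
\begin{equation}\label{theta}
|\theta|\lesssim\omega^3,\qquad|\chi-\theta|+|\theta'|\lesssim\gamma\omega^3,\qquad\gamma(t):=\langle t\rangle^{-1}+\langle t-T\rangle^{-1}.
\end{equation}
Note that $\|\gamma\|_{\ell^2L^\infty}\lesssim1$.

\textbf{Step 2: the part generated by low frequencies.} For $k\ge1$ define
\[
a_k=\sum_{k_1+k_2+k_3=k-1}\cR(\theta a_{k_1}\bar a_{k_2}a_{k_3}).
\]
Expanding the recursion writes $a_k$ as a sum of terms $a_{\mathcal T}$, one for each ternary tree $\mathcal T$ with $k$ internal nodes. There are $\frac1{2k+1}\binom{3k}k\le8^k$ such trees. Each term contains $2k+1$ factors $a_0$ or $\bar a_0$ and $k$ factors $\theta$. Its spectrum therefore lies in
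\begin{equation}\label{spec}
\{|\tau|\le130(k+1),\ |\xi|\le130(k+1)\}.
\end{equation}
By Lemma \ref{lemR} and \eqref{theta},
\[
\|\cR(\theta f_1\bar f_2f_3)\|_{Y^r}\le C\prod_{j=1}^3\|\omega f_j\|_{Y^{r_j}}\qquad\text{if }\frac1r=\sum_{j=1}^3\frac1{r_j}\le1,
\]
with $C$ independent of the exponents. Apply this at each node, using $\omega\le1$ and measuring a subtree with $l$ leaves in $Y^{(2k+1)r/l}$. We obtain $\|a_{\mathcal T}\|_{Y^r}\le C^k\|\omega a_0\|_{Y^{(2k+1)r}}^{2k+1}$. We take $r=\infty$ and $r=2$ and use \eqref{a0}. For small $\eta$, the sums over trees with $k$ internal nodes satisfy
\begin{align}
\sum_{\mathcal T}\|a_{\mathcal T}\|_Y&\le(C\eta)^{2k+1}&&(k\ge1),\label{tree1}\\
\sum_{\mathcal T}\|a_{\mathcal T}\|_{Y^2}&\le C^k\|\omega a_0\|_Y^{2k+1-q/2}\|\omega a_0\|_{Y^q}^{q/2}\lesssim e^{-k}e^{c_0\lambda/2}&&(k\ge7).\label{tree2}
\end{align}
In \eqref{tree2} we used $2k+1-q/2\ge k$.

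Let $k_0=\lfloor c_0\lambda\rfloor$, which is at least $7$ if $\lambda_0$ is large, and set
\[
a=\sum_{0\le k<k_0}a_k,\qquad\mathcal E=a_0+\cR(\theta F(a))-a .
\]
By \eqref{spec}, the spectrum of $a$ lies in $\{|\tau|\le\lambda/10,\ |\xi|\le\lambda/10\}$. For $k\ge1$, the identity $a_k=Q_{200(k+1)}a_k$ bounds $a_k$ and $\partial_ta_k$ in $L^\infty L^4$ by $Ck^2\|a_k\|_Y$. Hence \eqref{a0} and \eqref{tree1} give
\begin{equation}\label{abounds}
\|a-a_0\|_{L^\infty L^4}\lesssim\eta^3,\qquad\|\omega a\|_{L^\infty L^4}+\|\omega\partial_ta\|_{L^\infty L^4}\lesssim\eta .
\end{equation}
The error $\mathcal E$ is the sum of $\cR(\theta a_{k_1}\bar a_{k_2}a_{k_3})$ over $k_1,k_2,k_3<k_0$ with $k_1+k_2+k_3+1\ge k_0$. It is thus a sum over distinct trees with at least $k_0$ internal nodes. By \eqref{tree1} and \eqref{tree2}, if $\lambda_0$ is large in terms of $\eta$,
\begin{equation}\label{error}
\|\mathcal E\|_Y\lesssim\eta^3,\qquad\|\mathcal E\|_B\lesssim\lambda^{1/2}\|\mathcal E\|_{Y^2}\lesssim\lambda^{1/2}e^{-c_0\lambda/2}\le\eta^3 .
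\end{equation}

\textbf{Step 3: the remainder.} Let $b=u-a$. We claim that
\begin{equation}\label{bbound}
\|b\|_Y+\|b\|_B\lesssim\eta^3 .
\end{equation}
The $Y$ bound follows from \eqref{ua0} and \eqref{abounds}. Put $\mathcal N(g)=F(a+g)-F(a)$. By \eqref{inteq}, $b$ is a fixed point of
\[
\Phi(g)=f+\cR(\chi\mathcal N(g)),\qquad f=w+\mathcal E+\cR((\chi-\theta)F(a)).
\]
The $L^{4/3}$-valued function $(\chi-\theta)F(a)$ has jumps of size $O(\eta^3)$ at $0$ and $T$. Elsewhere it and its derivative are $O(\eta^3\gamma)$, by \eqref{theta} and \eqref{abounds}. For $|h|\le1$ its difference $d_h$ therefore has $Z'$ norm $O(\eta^3|h|^{1/p'})$. Since $1/p'>1/2$, we conclude from \eqref{data} and \eqref{error} that
\[
\|f\|_Y+\|f\|_B\le C_1\eta^3 .
\]
By Lemma \ref{lemR}, $\Phi$ is a contraction of the ball $\{\|g\|_Y\le\eta\}$, which contains $b$. So the iterates $\Phi^j(0)$ converge to $b$ in $Y$. It suffices to prove
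\begin{equation}\label{nonlin}
\|\chi\mathcal N(g)\|_{B'}\lesssim\eta^2\|g\|_B\qquad\text{whenever }\|g\|_Y,\ \|g\|_B\le\eta .
\end{equation}
Indeed, all the iterates then have $B$ norm at most $2C_1\eta^3$, and this bound passes to $b$ by Fatou's lemma.

The expression $\mathcal N(g)$ is a sum of cubic monomials, each containing $g$ or $\bar g$. Thus $\|\chi\mathcal N(g)\|_{Z'}\lesssim\eta^2\|g\|_Z$ by \eqref{Holder}. For $0<|h|\le1$ write
\[
d_h(\chi\mathcal N(g))=\chi(\cdot+h)\,d_h\mathcal N(g)+(d_h\chi)\mathcal N(g).
\]
Only times at which $\omega\sim1$ occur here, and at these times $\|d_ha\|_4\lesssim\eta|h|$. By \eqref{Holder}, the first term has $Z'$ norm $\lesssim\eta^2(\|d_hg\|_Z+|h|\|g\|_Z)$.

The second term is supported in two intervals of length at most $|h|$. Let $\mu=\min\{|h|^{-1},\lambda\}$, $g_1=Q_\mu g$ and $g_2=g-g_1$. Pointwise,
\[
|\mathcal N(g)|\lesssim|g_2|(|a|+|g_1|+|g_2|)^2+|g_1|(|a|+|g_1|)^2 .
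\]
We apply \eqref{Holder} to the first summand, and put all factors of the second in $L^\infty L^4$. By \eqref{Bprop},
\[
\|(d_h\chi)\mathcal N(g)\|_{Z'}\lesssim\eta^2\big(\mu^{-1/2}+|h|^{1/p'}\big)\|g\|_B\lesssim\eta^2(|h|+\lambda^{-1})^{1/2}\|g\|_B .
\]
This proves \eqref{nonlin} and \eqref{bbound}. Since $P_{>\lambda}u=P_{>\lambda}b$, the $Z$ bound in \eqref{goal} follows.

\textbf{Step 4: the energy increment.} Set
\[
U=Q_\lambda u=a+Q_\lambda b,\qquad W=u-U=(1-Q_\lambda)b .
\]
From \eqref{Bprop}, \eqref{ua0}, \eqref{abounds} and \eqref{bbound} we get
\begin{equation}\label{UW}
\|U-Pu\|_{L^\infty L^4}+\lambda^{1/2}\|W\|_Z+\lambda^{-1/2}\|\partial_tQ_\lambda b\|_Z\lesssim\eta^3 .
\end{equation}
Let $\tilde Q=\psi(-i\partial_t/\lambda)$, so that $\tilde Q^2=Q_\lambda$, and let $V=\tilde Qu$. Pairing the equation $iV_t+\Delta^2V+\tilde Q(\chi F(u))=0$ with $V_t$ gives
\[
\tfrac12\tfrac d{dt}\|\Delta V\|_2^2+\big(V_t,\tilde Q(\chi F(u))\big)=0 .
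\]
The second term decays rapidly in $t$. As $t\to-\infty$, $\|\Delta V(t)\|_2^2$ tends to $\|\Delta\psi(\Delta^2/\lambda)u_0\|_2^2$, which is at most $2\eta^6$ by \eqref{H}. We integrate over $\R$, discard the nonnegative limit at $+\infty$, and use the symmetry of $\tilde Q$. The result is
\[
\int_0^T(U_t,F(u))\,dt\le\eta^6 .
\]
This is where the defocusing sign is used. Consequently
\begin{equation}\label{increment}
\tfrac14\|U(T)\|_4^4\le\tfrac14\|U(0)\|_4^4+\eta^6+\Big|\int_0^T\big(a_t+\partial_tQ_\lambda b,\ F(u)-F(U)\big)dt\Big| .
\end{equation}

By \eqref{Holder} and \eqref{UW}, the contribution of $\partial_tQ_\lambda b$ is $\lesssim\eta^2\|\partial_tQ_\lambda b\|_Z\|W\|_Z\lesssim\eta^8$. For the contribution of $a_t$, put $b^*=|b|+|Q_\lambda b|$ and expand
\[
F(u)-F(U)=2|a|^2W+a^2\bar W+O\big(|W|\,b^*(|a|+b^*)\big).
\]
The last term contributes $\lesssim\eta^2\|W\|_Z\|b\|_Z\lesssim\eta^8$. The other two contribute
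\[
\int_\R\chi\,(\partial_tF(a),W)\,dt=\int_\R\big(\theta\,\partial_tF(a),(1-Q_\lambda)b\big)dt+\int_\R(\chi-\theta)(\partial_tF(a),W)\,dt .
\]
The first integral on the right vanishes, because $\theta\,\partial_tF(a)\in Z'$ has spectrum in $\{|\tau|\le2+3\lambda/10\}$ and is annihilated by $1-Q_\lambda$. By \eqref{theta} and \eqref{abounds}, the second is
\[
\lesssim\eta^3\int\gamma(t)\|W(t)\|_4\,dt\lesssim\eta^3\|W\|_Z\lesssim\eta^6 .
\]
Finally, $\|U(0)\|_4\lesssim\eta^3$ by \eqref{data} and \eqref{UW}. So \eqref{increment} gives $\|U(T)\|_4^4\lesssim\eta^6$, and \eqref{UW} gives $\|Pu(T)\|_4\lesssim\eta^{3/2}$. This completes the proof of \eqref{goal}.
\end{proof}

\section{Proof of the Main Theorems}
Fix $\eta\le\frac12$ so small that Proposition \ref{ACL} applies and \eqref{high} below holds, and fix the corresponding $\lambda_0$. These choices depend only on $n$. We first show that \eqref{apriori} holds for all time unless the mass is exponentially large in $\lambda$.

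\begin{proposition}\label{global}
There is $C_*=C_*(n)$ with the following property. Let $\lambda\ge\lambda_0$, and let $u_0\in\dot H^{s_c}$ satisfy \eqref{H}.
\begin{enumerate}
\item[(i)] The solution exists on $[0,e^{c_0\lambda}]$.
\item[(ii)] If $A\ge\max\{\lambda,\|u_0\|_2\}$ and $A^{C_*}<e^{c_0\lambda}$, then the solution exists on $[0,\infty)$ and $\|u\|^q_{S([0,\infty))}\le A^{C_*}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Restricting $\hat u_0$ to $\{1/j\le|\xi|\le j\}$ preserves the hypotheses and gives $H^\infty$ data converging to $u_0$ in $\dot H^{s_c}$. By Proposition \ref{local}(ii) and (iii), it is enough to prove uniform $S$ bounds for $u_0\in H^\infty$.

As long as \eqref{apriori} holds, \eqref{concl} gives $\|u\|_{S([0,T])}^q\le\eta^q(T+1)$. For $T\le e^{c_0\lambda}$ this is strictly less than $e^{c_0\lambda}$, so (i) follows by continuity.

For (ii), again by continuity, it suffices to show that \eqref{apriori} implies $\|u\|_{S([0,T])}^q\le A^{C_*}$. We may therefore use \eqref{concl}.

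\textbf{Step 1: averaged decay.} Let $v=P_{\le8\lambda}u$ and $v_0=P_{\le\lambda}u$. Since $P_{\le8\lambda}F(v_0)=F(v_0)$, the function $v$ solves the equation of Proposition \ref{virial} with
\[
G=\big(F(v)-F(v_0)\big)-P_{\le8\lambda}\big(F(u)-F(v_0)\big).
\]
We have $u-v_0=P_{>\lambda}u$ and $v-v_0=P_{\le8\lambda}P_{>\lambda}u$. Hence \eqref{concl} and \eqref{Holder} give $\|\chi G\|_{Z'}+\|\chi(u-v)\|_Z\lesssim1$. If $J\subset[0,T]$ is an interval with $|J|\ge1$, it follows that $\|G\|_{L^1(J;L^{4/3})}\lesssim|J|^{1/2}$. Conservation of mass gives $\|v\|_{H^6}\lesssim\lambda^6A\le A^7$. By Proposition \ref{virial} and $Z\subset L^2L^4$,
\begin{equation}\label{avg}
\frac1{|J|}\int_J\|u(t)\|_4^2\,dt\lesssim A^{14}|J|^{-1/280}.
\end{equation}

\textbf{Step 2: the influence of the past.} For $t_1\in[0,T]$ consider the free wave
\[
z_{t_1}(t)=e^{i(t-t_1)\Delta^2}u(t_1)-e^{it\Delta^2}u_0=i\int_0^{t_1}e^{i(t-t')\Delta^2}F(u(t'))\,dt' .
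\]
We claim that, for a large $C_2=C_2(n)$, every interval $J=[t_0,t_0+A^{C_2}]\subset[0,T]$ contains a time $t_1$ with
\begin{equation}\label{past}
\|z_{t_1}\|_{S([t_1,\infty))}\le\delta_0/2 .
\end{equation}

By \eqref{disphigh}, \eqref{conv} and $\|\chi u\|_Y\le\eta$, for every $t_1$ and every integer $j\ge0$,
\[
\|(1-P)z_{t_1}\|_{S([t_1+j,t_1+j+1])}\lesssim\eta^3\langle j\rangle^{1-n/4},
\]
with a constant independent of $\eta$. Since $q(\frac n4-1)=\frac{4(n-4)}{8-n}\ge\frac43$, we can sum the $q$-th powers. For small $\eta$ this gives
\begin{equation}\label{high}
\|(1-P)z_{t_1}\|_{S([t_1,\infty))}\le C\eta^3\le\delta_0/4 .
\end{equation}

For the low frequencies we use \eqref{disp} and $\|F(u)\|_1\le A\|u\|_4^2$. For $t\ge t_1$,
\[
\|Pz_{t_1}(t)\|_\infty\lesssim A\,g(t_1),\qquad g(t_1)=\int_0^{t_1}\langle t_1-t'\rangle^{-n/4}\|u(t')\|_4^2\,dt' .
\]
Let $t_1\in J$. By \eqref{concl}, the times $t'\le t_0$ contribute $O(\langle t_1-t_0\rangle^{-1/4})$ to $g(t_1)$. The contribution of the times $t'\ge t_0$, averaged over $t_1\in J$, is controlled by \eqref{avg}. So some $t_1\in J$ has $g(t_1)\lesssim A^{14}|J|^{-1/280}$. As $\|z_{t_1}(t)\|_2\le2A$, interpolation and \eqref{St1} give
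\[
\|Pz_{t_1}\|_{L^\infty([t_1,\infty);L^4)}\lesssim A^8|J|^{-1/560},\qquad\|Pz_{t_1}\|_{L^pL^4}\lesssim A .
\]
Therefore $\|Pz_{t_1}\|_{S([t_1,\infty))}\le CA^8|J|^{-(1-p/q)/560}$. Since $A\ge2$, this is at most $\delta_0/4$ when $C_2$ is large. This proves \eqref{past}.

\textbf{Step 3: summation.} By \eqref{H}, $\|u_0\|_{\dot H^{s_c}}\lesssim A$. By \eqref{St2}, we can divide $[0,T]$ into $O(A^q)$ intervals $I$ with $\|e^{it\Delta^2}u_0\|_{S(I)}\le\delta_0/2$. If $|I|\le A^{C_2}$, then $\|u\|_{S(I)}^q\lesssim A^{C_2}$ by \eqref{concl}. Otherwise, choose $t_1$ satisfying \eqref{past} in the initial segment of $I$ of length $A^{C_2}$. The part of $I$ before $t_1$ again contributes $O(A^{C_2})$. On the rest of $I$ the free evolution of $u(t_1)$ has $S$ norm at most $\delta_0$, so $u$ has $S$ norm at most $2\delta_0$ by Proposition \ref{local}(i). Altogether $\|u\|_{S([0,T])}^q\le CA^{q+C_2}\le A^{C_*}$ for a suitable $C_*$.
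\end{proof}

It remains to find a scale at which \eqref{H} holds. The symmetry $u(t)\mapsto\bar u(-t)$ preserves \eqref{Eq} and \eqref{H}, so we consider only positive times.

\begin{proof}[Proof of Theorem \ref{hom}]
Let $u_0\in\dot H^{s_c}$, and for $K>0$ put
\[
\varepsilon(K)=K^{n-8}\int\min\{|\xi|,K\}^4|\hat u_0(\xi)|^2d\xi .
\]
By Fubini's theorem,
\[
\int_0^\infty\varepsilon(K)\frac{dK}K=\Big(\frac1{n-4}+\frac1{8-n}\Big)\|u_0\|_{\dot H^{s_c}}^2<\infty .
\]
Since $\int_2^\infty\frac{dK}{K\log K}=\infty$, there are arbitrarily large $K$ with $\varepsilon(K)\le1/\log K$.

Given a large $K$, set
\[
\lambda=(\log K)^{5/4},\qquad\Lambda=K\lambda^{-1/4},
\]
and rescale by \eqref{scaling}. For the data $u_0^\Lambda$, the left side of \eqref{H} equals
\begin{equation}\label{scaled}
\lambda^{\frac{8-n}4}\varepsilon(K)+\int\min\Big\{1,\Big(\frac{|\xi|}\Lambda\Big)^{\frac{8-n}2}\Big\}|\xi|^{n-4}|\hat u_0(\xi)|^2d\xi .
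\end{equation}
Because $n\ge5$, we have $\lambda^{(8-n)/4}\le(\log K)^{15/16}$. The first term therefore tends to zero along the values of $K$ chosen above. The second tends to zero by dominated convergence. Thus $u_0^\Lambda$ satisfies \eqref{H} for arbitrarily large $K$. By Proposition \ref{global}(i), $u$ exists up to the time
\[
\Lambda^{-4}e^{c_0\lambda}\ge K^{-4}\exp\big(c_0(\log K)^{5/4}\big),
\]
which tends to infinity with $K$. So $u$ is global. Uniqueness and continuous dependence are part of Proposition \ref{local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Scattering.} Let $u_0\in H^s$ with $s\ge s_c$, and let $K,\lambda,\Lambda$ be as in the preceding proof. If $K\ge\|u_0\|_2^2$, then
\[
\|u_0^\Lambda\|_2=\Lambda^{s_c}\|u_0\|_2\le K^2=:A .
\]
Once $K$ exceeds a constant depending only on $n$, we also have $\lambda_0\le\lambda\le A$ and $A^{C_*}<e^{c_0\lambda}$. Fix one such $K$ for which \eqref{scaled} is at most $\eta^6$. Proposition \ref{global}(ii), time reversal and scale invariance give
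\begin{equation}\label{final}
\|u\|_{S(\R)}^q\le2K^{2C_*}.
\end{equation}
Global well-posedness, boundedness and scattering in $H^s$ now follow from Proposition \ref{local}(iii).

\textbf{Uniform bounds.} Suppose that $s>s_c$, and let $\sigma=\min\{s-s_c,\frac14\}$. Since $2\sigma\le\frac{8-n}2$, for every large $K$ the quantity \eqref{scaled} is at most
\[
\big(\lambda^{\frac{8-n}4}K^{-2\sigma}+\Lambda^{-2\sigma}\big)\|u_0\|_{\dot H^{s_c+\sigma}}^2\lesssim_sK^{-\sigma}\|u_0\|_{H^s}^2 .
\]
We may therefore take $K=C_s(1+\|u_0\|_{H^s})^{2/\sigma}$ in \eqref{final}. This gives the first estimate in \eqref{uniform}, and the second follows from Proposition \ref{local}(iii).
\end{proof}

\end{document}
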